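\documentclass[11pt]{article}

\usepackage{a4wide, amsmath, amsfonts, amssymb, mathrsfs, amsthm, enumitem}
\usepackage{hyperref}

\allowdisplaybreaks[3]
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}

\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Rec}{\mathcal{R}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Tr}{\mathsf{T}}
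\newcommand{\fa}{\mathsf{a}}
\newcommand{\fb}{\mathsf{b}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\title{It\^o Integrals as Models and Singular SPDEs\\ with Lipschitz Noise Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  We prove that It\^o integrals with arbitrary predictable integrands lift to models in the sense of regularity structures, in the full subcritical regime. More precisely, the additive noise of a renormalised model can be translated by $G\dot W$ whenever the spatial regularity of the integrand~$G$ satisfies an explicit power counting condition. No new counterterm is needed, the model may itself be built from the Wiener process~$W$, and the lift obeys a Burkholder--Davis--Gundy type inequality and is locally Lipschitz continuous in~$G$. As a consequence, we obtain existence and uniqueness for singular stochastic partial differential equations with an It\^o noise whose coefficient is merely Lipschitz continuous, and possibly non-local and random. The regularity thresholds are optimal for the $\Phi^4_3$ equation, the KPZ equation and the two-dimensional generalised parabolic Anderson model.
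\end{abstract}

\section{Introduction}

Stochastic partial differential equations can be solved by two methods which have little in common. It\^o's calculus accepts any predictable integrand. It therefore treats noise coefficients that are merely Lipschitz continuous, non-local or random, but it gives no meaning to the ill-defined products in the KPZ equation or the $\Phi^4_3$ equation. Hairer's theory of regularity structures~\cite{Hairer2014} does define these products. It first lifts the noise to a \emph{model}, a finite family of renormalised multilinear functionals of the noise, and then solves the equation pathwise. In return, the noise coefficients have to be smooth local functions of the solution. Moreover, the general convergence theorems for models \cite{CH,LOTT,HS,BH} rest on cumulant bounds or on a spectral gap inequality, and a general It\^o integral has neither.

Liu, Pr\"omel and Teichmann~\cite{LPT} proposed to combine the two methods. They showed that Besov spaces of modelled distributions over a fixed model carry a stochastic integral, and that this integral commutes with reconstruction. The equations solved in~\cite{LPT} need no renormalisation, and there is an obstacle to treating singular ones over a fixed model. The response of the heat equation to an It\^o noise $G\dot W$ has parabolic regularity below one, whereas the products in the equations named above require a local description of order above one. This suggests that the It\^o integral has to enter the model itself.

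For ordinary differential equations this step is well understood. Semimartingales lift to rough paths and the lift satisfies Burkholder--Davis--Gundy inequalities \cite{CL,FV,CF}. A deterministic rough path and a martingale have a joint lift \cite{DOR,FZK}, and equations with a rough term and a Lipschitz It\^o term are well posed~\cite{FHL}. Much less is known in space-time. Hairer and Weber~\cite{HW} lifted a stochastic convolution to a rough path in the space variable in order to solve Burgers type equations. Hairer and Pardoux~\cite{HP} identified the It\^o solution of the stochastic heat equation with a renormalised solution when the coefficient is of class~$\mathcal{C}^5$. Kern~\cite{Kern} proved a stochastic reconstruction theorem, and Grazieschi, Matetski and Weber~\cite{GMW} bounded iterated integrals against the martingales of particle systems. We are not aware of a general result which lifts an It\^o integral to a model.

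The main result of this article (Theorem~\ref{thm:main}) provides such a lift. Consider a subcritical semilinear heat equation and suppose that its renormalised models $Z_\eps[0]$ converge as a mollification parameter~$\eps$ tends to zero. Add a mollification of $G\dot W$ to the additive noise, where $G$ is predictable, and let $Z_\eps[G]$ be the model obtained with the \emph{same} renormalisation constants. We prove that $Z_\eps[G]$ converges to a model $Z_0[G]$ and that
\begin{equation*}
  \E\big[\|Z_0[G];Z_0[\bar G]\|^p\big]^{\frac1p}\lesssim \Big(\E\int_0^T\|G_t-\bar G_t\|_\eta^q\dd t\Big)^{\frac1q}
\end{equation*}
on bounded sets of integrands, where $\|\cdot\|_\eta$ measures spatial regularity of order~$\eta$. No regularity of $G$ in time or in the sense of Malliavin calculus is required. The model $Z_0[0]$ may be an arbitrary deterministic admissible model, and it may also be built from $W$ itself. The condition on $\eta$ is a power counting in which at most two noises of each tree are replaced, however large the trees are. It reads $\eta>-\frac34$ for the $\Phi^4_3$ equation, $\eta>-\frac12$ for the two-dimensional generalised parabolic Anderson model and $\eta>0$ for the KPZ equation. None of these three thresholds can be lowered, see Proposition~\ref{prop:sharp}.

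The proof has a deterministic and a probabilistic part. In the first we bound the first and second variation of a model under an impulse given at a single time~$s$ (Theorem~\ref{thm:variation}). The first variation is square integrable in~$s$ and the second one is integrable, as It\^o's formula requires. Translations of models by Cameron--Martin or more regular directions were studied in \cite{CFG,HM,Sch}, and the idea of treating the derivative of a model as a modelled distribution in an induction over trees comes from \cite{LOTT,HS}. In the second part we switch the integrand on gradually in time, in the manner of Lindeberg's replacement method. This avoids the anticipating integrals which would otherwise appear when the model depends on~$W$.

As an application we prove existence and uniqueness for singular equations with a Lipschitz It\^o coefficient (Theorem~\ref{thm:spde}). As in~\cite{HW}, a pathwise solution map is placed inside a probabilistic fixed point problem. Two examples are
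\begin{equation*}
  \partial_t u=\Delta u+g(u)\zeta+\sigma(u)\dot W
  \qquad\text{and}\qquad
  \partial_t u=\Delta u-u^3+\infty u+(\mathrm{Id}+\Sigma(u))\dot W .
\end{equation*}
In the first one, $\zeta$ is a noise of any subcritical regularity whose models converge, $W$ is suitably coloured in space and $\sigma$ is any Lipschitz function. In the second one, $\dot W$ is space-time white noise on~$\T^3$ and $\Sigma$ is a bounded Lipschitz map with values in operators that are smoothing of order larger than~$\frac32$. In this case the solution is global. The predictable part of the noise is thus of lower order than white noise. We do not treat a singular equation in which space-time white noise is multiplied pointwise by a Lipschitz function of the solution.

\medskip
\noindent{\bf Organization of the paper:} Section~\ref{sec:translation} constructs the translation of a model and estimates its variations. The lift of It\^o integrals is obtained in Section~\ref{sec:lift} and applied to singular equations in Section~\ref{sec:spde}. Section~\ref{sec:examples} contains the examples and the proof of optimality.

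\medskip
\noindent{\bf Notation:} We write $\T^d=(\R/2\pi\mathbb{Z})^d$ and regard functions on $\T^d$ as periodic functions on~$\R^d$. A space-time point $z$ has time coordinate~$t_z$. We use the parabolic norm $|(t,x)|=|t|^{1/2}\vee|x|$, with balls $Q(z,r)$, and the parabolic degree $|n|=2n_0+n_1+\dots+n_d$ of $n\in\N^{d+1}$. The letter $k$ always denotes a spatial multi-index with $|k|\le1$. A \emph{test function} $\phi$ is supported in $Q(0,1)$ and has derivatives bounded by one up to a large fixed order, and $\phi^\lambda_z$ is its $L^1$-preserving parabolic rescaling around~$z$, with $\lambda\in(0,1]$. The space $\mathcal{C}^a$ is the closure of the smooth functions in the Besov space $B^a_{\infty,\infty}(\T^d)$. We fix a kernel $K$ as in \cite[Sections~5 and~7]{Hairer2014}: it is compactly supported, smooth away from the origin and equal to the heat kernel near the origin, it vanishes for negative times, and it annihilates polynomials of degree at most two.

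\section{Translation of models}\label{sec:translation}

We consider systems of the form
\begin{equation}\label{eq:spde}
  \partial_t u=\Delta u+\sum_{l\ge0}F_l(u,\nabla u)\,\zeta_l+\xi,\qquad \zeta_0=1,
\end{equation}
on $\T^d$, with finitely many noises. We begin by recalling the part of the associated regularity structure \cite{Hairer2014,BHZ} that is needed to solve~\eqref{eq:spde}.

The additive noise $\xi$ is represented by a symbol $\Xi$ of degree $|\Xi|<-1$. For a system there is one such symbol for each component, and we suppress this index. The noises $\zeta_l$ are represented by symbols $\Xi_l$, with $\Xi_0=\1$ and $|\Xi_l|<0$ for $l\ge1$. We fix a set of \emph{node types} $(l;k_1,\dots,k_J)$, $J\ge0$, which is stable under deleting or permuting the $k_i$ and under replacing $l$ by~$0$. A \emph{tree} is either $\Xi$ or a commutative product
\begin{equation}\label{eq:tree}
  \tau=X^n\,\Xi_l\prod_{i=1}^J\I_{k_i}\tau_i,\qquad |\tau|:=|n|+|\Xi_l|+\sum_{i=1}^J(|\tau_i|+2-|k_i|),
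\end{equation}
where $(l;k_1,\dots,k_J)$ is a node type and the $\tau_i$ are trees of negative degree. We write $\I=\I_0$ and set $\I_k\1=0$. Let $\W$ be the set of trees of negative degree.

\begin{assumption}[Subcriticality]\label{ass:sub}
  Only finitely many trees have degree below any given number, and only the $X^n$ have integer degree. With $\alpha:=2+\min_{\tau\in\W}|\tau|$, every node type with $J\ge1$ satisfies $|\Xi_l|+\sum_i(\alpha-|k_i|)>\alpha-2$.
\end{assumption}

This assumption is in force throughout. Applying it after deleting the branches $i'\neq i$ with $\alpha>|k_{i'}|$ gives
\begin{equation}\label{eq:sub}
  |\Xi_l|+2-|k_i|+\sum_{i'\neq i}\big((\alpha-|k_{i'}|)\wedge0\big)>0\qquad\text{for every }i.
\end{equation}
Fix $\gamma\in(0,1)$ smaller than every positive degree of a tree, and set
\begin{equation*}
  V:=\mathrm{span}(\W\cup\{\1\}),\qquad V_k:=\mathrm{span}\big(\I_k\W\cup\{X^n:|n|\le2-|k|\}\big),\qquad \mathcal{T}:=V+\sum_kV_k .
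\end{equation*}
We call $\gamma$ the \emph{level} of $V$ and $\gamma+2-|k|$ the level of~$V_k$. In each of these spaces, terms whose degree is not below the level are discarded. The abstract derivative $\mathscr{D}^k\colon V_0\to V_k$ sends $\I\tau$ to $\I_k\tau$ and differentiates polynomials. The norm of the component of degree $a$ is denoted by $|\cdot|_a$.

The structure group consists of the multiplicative linear maps $A$ which fix the noises, add constants to the $X_i$, and satisfy $A\I_k\tau=\I_kA\tau+\mathscr{D}^kp_\tau$ for $\tau\in\W$, with polynomials $p_\tau$ of degree less than $|\tau|+2$. Let $\W_N\subset\W$ be the set of trees with at most $N$ edges~$\I_k$, and let $\mathcal{T}_N\subset\mathcal{T}$ be spanned by $\W_N$, the $\I_k\W_N$ and the polynomials. This space is invariant under the structure group.

\begin{definition}[cf.\ Definitions~2.17 and~5.9 in \cite{Hairer2014}]
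  An \textit{admissible model} $Z=(\Pi,\Gamma)$ consists of linear maps $\Pi_z$ from $\mathcal{T}$ to space-time distributions and of elements $\Gamma_{yz}$ of the structure group, periodic in space, with the following properties:
  \begin{itemize}
    \item $\Pi_z=\Pi_y\Gamma_{yz}$ and $\Gamma_{xy}\Gamma_{yz}=\Gamma_{xz}$.
    \item $\Pi_z\1=1$, $\Pi_z(X^n\tau)=(\cdot-z)^n\Pi_z\tau$ and $\Pi_z\I_k\tau=\partial^k\Pi_z\I\tau$. Moreover, $\Pi_z\I\tau-K*\Pi_z\tau$ is a polynomial of degree less than $|\tau|+2$.
    \item For every compact time interval $I$ there is a constant $C$ such that
    \begin{equation*}
      |\langle\Pi_z\tau,\phi^\lambda_z\rangle|\le C\lambda^{|\tau|}\quad\text{and}\quad|\Gamma_{yz}\tau|_a\le C|y-z|^{|\tau|-a}
    \end{equation*}
    for all basis vectors $\tau$, all test functions $\phi$, and $t_y,t_z\in I$ with $|y-z|\le1$.
  \end{itemize}
  The best constant is denoted by $\|Z\|_I$, and the best constant for $(\Pi-\bar\Pi,\Gamma-\bar\Gamma)$ by $\|Z;\bar Z\|_I$. An index $N$ indicates the restriction to~$\mathcal{T}_N$.
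\end{definition}

A \emph{modelled distribution} of level $\beta$ is a function $F$ with locally bounded components such that $|F(y)-\Gamma_{yz}F(z)|_a\lesssim|y-z|^{\beta-a}$ locally, for $a<\beta$. Functions with values in $V$ or $V_k$ are considered at the level of that space. The Taylor lift of a smooth function $\chi$ is denoted by~$\hat\chi$. We use the following results from~\cite{Hairer2014}.

\begin{enumerate}[label=(F\arabic*)]
  \item \emph{Reconstruction} (Theorem~3.10, Remark~3.15, Proposition~5.28, Lemma~2.12). For $\beta>0$ there is a unique distribution $\Rec F$ with $|\langle\Rec F-\Pi_zF(z),\phi_z^\lambda\rangle|\lesssim\lambda^\beta$. It satisfies $\Rec\mathscr{D}^kF=\partial^k\Rec F$, and $\Rec F(y)=(\Pi_yF(y))(y)$ if the model is smooth. On an open set where $F$ takes values in the polynomials, $F$ is the Taylor lift of $\Rec F$. By uniqueness, $\Rec(\hat\chi F)=\chi\Rec F$ if $F$ takes values in $V$ and has no component along~$\Xi$.
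  \item \emph{Products} (Theorem~4.7). If $F_i$ has level $\beta_i$ and no component of degree below $a_i\le0$, then $F_1F_2$ has level $(\beta_1+a_2)\wedge(\beta_2+a_1)$. This only involves the multiplicative extension of~$\Gamma$. By~\eqref{eq:sub}, if the $F_i$ take values in $V_{k_i}$, then $\Xi_l\prod_iF_i$ is a modelled distribution with values in~$V$.
  \item \emph{Integration} (Theorem~5.12). There is a bounded linear map $\K$ from $V$-valued to $V_0$-valued modelled distributions such that $\K F-\I F$ takes values in the polynomials and $\Rec\K F=K*\Rec F$.
  \item \emph{Extension} (Theorem~5.14). An admissible model on $\mathcal{T}_N$ is determined and bounded by its restriction to~$\W_N$.
  \item \emph{Dyadic criterion} (Proposition~3.32). There is a compactly supported function $\phi$ such that, given a bound for $\Gamma$ on $\W_N$, the seminorm of $\Pi$ on $\W_N$ is controlled by the supremum of $2^{i|\tau|}|\langle\Pi_z\tau,\phi_z^{2^{-i}}\rangle|$ over $\tau\in\W_N$, $i\in\N$ and $z$ in the parabolic grid of mesh~$2^{-i}$.
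\end{enumerate}
The constants in these results are polynomial in the seminorms of the model on the invariant subspace concerned, and each result has a Lipschitz version for two models. An estimate on a compact time interval uses seminorms on a larger compact interval. Since we only chain finitely many estimates, we omit the intervals within proofs.

\subsection{The translation operator}

Let $Z$ be an admissible model and $h\in C^1_b(\R\times\T^d)$. We first describe the trees of the noise $\xi+h$ as modelled distributions for~$Z$. For a base point $z$, define a linear and multiplicative map $g_z$ recursively by $g_zX^n=\Gamma_{\cdot z}X^n$, $g_z\Xi_l=\Xi_l$ and
\begin{equation}\label{eq:g}
  g_z\Xi=\Xi+h\1,\qquad g_z\I_k\tau=\Gamma_{\cdot z}\I_k\tau+\mathscr{D}^k\K\big(g_z\tau-\Gamma_{\cdot z}\tau\big).
\end{equation}
By (F2) and (F3), every $g_z\tau$ is a modelled distribution. For $h=0$ it equals $\Gamma_{\cdot z}\tau$. Since $\Gamma_{yz}\I_k\tau-\I_k\Gamma_{yz}\tau$ is a polynomial, induction over trees gives
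\begin{equation}\label{eq:base}
  g_z=g_y\Gamma_{yz}.
\end{equation}
Next we recentre. Define an element $A_z$ of the structure group recursively by $A_zX=X$ and
\begin{equation}\label{eq:A}
  A_z\I\tau=\I A_z\tau-\big[\text{polynomial terms of degree less than $|\tau|+2$ in }(g_z\I A_z\tau)(z)\big].
\end{equation}
Set $f_z:=g_zA_z$ and $S_z\tau:=(f_z\tau)(z)$. These maps have the following properties:
\begin{enumerate}[label=(\alph*)]
  \item $f_z$ is multiplicative, commutes with $\mathscr{D}^k$, and agrees with $g_z$ on polynomials and noises;
  \item $f_z\I\tau-\K f_z\tau$ is the Taylor lift of a polynomial of degree less than $|\tau|+2$;
  \item $S_z\tau-\tau$ only has components of degree larger than $|\tau|$.
\end{enumerate}
Property (a) is clear. Property (b) holds because $\Gamma_{\cdot z}\I\sigma-\K\Gamma_{\cdot z}\sigma$ takes values in the polynomials and has reconstruction $\Pi_z\I\sigma-K*\Pi_z\sigma$. Property (c) follows by induction, since by~\eqref{eq:A} the polynomial $S_z\I\tau-\I S_z\tau$ only has terms of degree larger than $|\tau|+2$. Conversely, (a)--(c) determine $f_z$, because (c) fixes the polynomial in~(b).

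\begin{definition}
  The \textit{translation} $\Tr_hZ=(\Pi^h,\Gamma^h)$ is given by $\Pi^h_z\tau:=\Rec f_z\tau$ and $\Gamma^h_{yz}:=A_y^{-1}\Gamma_{yz}A_z$.
\end{definition}

To compare this with renormalisation, let $Z$ be a smooth admissible model and let $\mathrm{Tay}_y$ denote the Taylor polynomial at $y$, written in the variable~$X$. Let $E_y$ be the multiplicative map with $E_yX=X$,
\begin{equation*}
  E_y\Theta=\Theta+\mathrm{Tay}_y(\Pi_y\Theta)\quad\text{for every noise }\Theta,\qquad E_y\I_k\tau=\I_kE_y\tau+\mathrm{Tay}_y(\Pi_y\I_k\tau).
\end{equation*}
It does not lower degrees. Given a linear form $\ell$ on $V$ with $\ell(\1)=1$, we call $Z$ the \emph{$\ell$-lift} of its noises if
\begin{equation}\label{eq:lift}
  (\Pi_y\tau)(y)=\ell(E_y\tau),\qquad\tau\in\W.
\end{equation}
The renormalised models of smooth noises constructed in \cite{BHZ} are of this form, and the numbers $\ell(\sigma)$ are the renormalisation constants. Indeed, $E_y\tau$ lists the subtrees of $\tau$ that contain the root, and \eqref{eq:lift} is the recursive formula of~\cite{Bruned} evaluated at the base point.

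\begin{proposition}\label{prop:translation}
  \begin{enumerate}[label=\textup{(\roman*)}]
    \item $\Tr_hZ$ is an admissible model with $\Pi^h\Xi=\Pi\Xi+h$. The map $h\mapsto\langle\Pi^h_z\tau,\phi\rangle$ is a continuous polynomial on $C^1_b$, whose coefficients are polynomially bounded in the seminorms of~$Z$.
    \item $\Tr_{h'}\Tr_hZ=\Tr_{h+h'}Z$.
    \item If $h$ is smooth and $Z$, $Z'$ are the $\ell$-lifts of $(\zeta,\xi)$ and $(\zeta,\xi+h)$, then $Z'=\Tr_hZ$.
  \end{enumerate}
\end{proposition}

\begin{proof}
  (i) By~\eqref{eq:base} we have $f_z=f_y\Gamma^h_{yz}$, and so $\Pi^h_z=\Pi^h_y\Gamma^h_{yz}$. The other algebraic properties follow from (a), (b), (F1) and (F3). If $\beta$ is the level of the space containing $\tau$, then
  \begin{equation}\label{eq:S}
    |\langle\Pi^h_z\tau-\Pi_zS_z\tau,\phi^\lambda_z\rangle|\lesssim\lambda^\beta,\qquad |S_y\Gamma^h_{yz}\tau-\Gamma_{yz}S_z\tau|_a\lesssim|y-z|^{\beta-a}.
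  \end{equation}
  The first bound is (F1). The second one expresses that $f_z\tau$ is a modelled distribution. By~(c), neither $S_y$ nor $S_y^{-1}$ lowers degrees, so \eqref{eq:S} implies the analytic bounds for $\Tr_hZ$. The last claim holds because the construction consists of finitely many bounded multilinear operations.

  (ii) Mark with a prime the objects which belong to the model $\Tr_hZ$ and the function~$h'$. Let $U$ be a modelled distribution for $\Tr_hZ$ and put $(SU)(y):=S_yU(y)$. By \eqref{eq:S}, $SU$ is a modelled distribution for $Z$ and $\Rec SU=\Rec'U$. The map $S$ commutes with products and with $\mathscr{D}^k$, and it fixes polynomials. By~(b), $S\K'U-\K SU$ takes values in the polynomials. Its reconstruction vanishes, so it is zero. Hence $Sf'_z$ satisfies (a)--(c) for the model $Z$ and the function $h+h'$. This identifies the maps $\Pi$ of the two models. The maps $\Gamma$ agree as well, since $f_y$ is injective by~(c), so that the relation $f_z=f_y\Gamma^h_{yz}$ determines~$\Gamma^h$.

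  (iii) The two models agree on $\mathcal{T}_0$ by (i) and (F4). Suppose that they agree on $\mathcal{T}_N$. Then $\Gamma^h=\Gamma'$ on $\W_{N+1}$ by multiplicativity. We have $E_yS_y=E'_y$ on noises and polynomials, and for $\sigma\in\W_N$
  \begin{equation*}
    E_yS_y\I_k\sigma=\I_kE_yS_y\sigma+\mathrm{Tay}_y(\Pi_yS_y\I_k\sigma)=\I_kE_yS_y\sigma+\mathrm{Tay}_y(\Pi'_y\I_k\sigma),
  \end{equation*}
  by the first bound in~\eqref{eq:S}. Thus $E_yS_y=E'_y$ on $\W_{N+1}$ by induction over trees. For $\tau\in\W_{N+1}$, (F1) and \eqref{eq:lift} now give
  \begin{equation*}
    (\Pi^h_z\tau)(y)=(\Pi_yS_y\Gamma^h_{yz}\tau)(y)=\ell(E_yS_y\Gamma^h_{yz}\tau)=\ell(E'_y\Gamma'_{yz}\tau)=(\Pi'_z\tau)(y).
  \end{equation*}
  By (F4) the models agree on $\mathcal{T}_{N+1}$.
\end{proof}

\subsection{First and second variation under an impulse}

Fix $\eta\in(-1,1)\setminus\{0\}$ and put $\eta_k:=(\eta-|k|)\wedge0$. In a tree $\tau\neq\Xi$, every copy of $\Xi$ belongs to a \emph{leaf} $\I_k\Xi$.

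\begin{definition}\label{def:power}
  For $\tau\neq\Xi$ and $j\in\{0,1,2\}$, let $w_j(\tau)$ be the smallest number obtained from $|\tau|$ when $j$ of the leaves $\I_k\Xi$ are counted with degree $\eta_k$ in place of $|\I_k\Xi|$. If $\tau$ has fewer than $j$ leaves, set $w_j(\tau)=\infty$. We say that $\eta$ satisfies the \textit{power counting condition} if
  \begin{equation}\label{eq:P}
    |\Xi|<\eta_0-1\qquad\text{and}\qquad w_1(\tau)\wedge w_2(\tau)>-2\quad\text{for all }\tau\in\W\setminus\{\Xi\}.
  \end{equation}
\end{definition}

The first inequality only says that the degree of $\Xi$ is below the regularity of the It\^o noise. It implies $\eta_k-|\I_k\Xi|>-1$. Under~\eqref{eq:P} we can therefore fix $\kappa\in(0,\frac12)$ so small that $(|\Xi|\vee(-2))+3\kappa<\eta_0-1$, that distinct degrees in $\W\cup\{\1\}$ differ by at least $\kappa$, and that the numbers $\tilde w_j:=w_j-j\kappa$ and $\mu:=1-2\kappa$ satisfy, for $j=1,2$,
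\begin{equation}\label{eq:kappa}
  \tilde w_j>-2\quad\text{on }\W\setminus\{\Xi\},\qquad \tilde w_j(\tau)\ge|\tau|-j\mu\quad\text{for all }\tau\neq\Xi.
\end{equation}

Fix a time $s$ and set $r(z):=|t_z-s|^{1/2}\wedge1$. An \emph{impulse} is a smooth function $h$ with compact support in $(s,\infty)\times\T^d$. We measure it by
\begin{equation*}
  [h]_s:=\sup_{t_y>s}\ \max_{k,\,|n|\le4}\ r(y)^{|n|-\eta_k+\kappa}\,|\partial^{n+k}K*h(y)|.
\end{equation*}
This quantity stays bounded along approximations of $\delta_s\otimes v$ with $v\in\mathcal{C}^\eta$, see Lemma~\ref{lem:impulse}. The objects $g_z$, $A_z$, $S_z$ and $\Pi^h_z$ are polynomials in~$h$, and we denote their homogeneous parts of degree $j$ by $g^{(j)}_z$, $A^{(j)}_z$, $S^{(j)}_z$ and~$\Pi^{(j)}_z$.

\begin{theorem}\label{thm:variation}
  Assume~\eqref{eq:P}. For every compact interval $I$ there are a compact interval $I'$ and a constant $C$ with the following property. Let $Z$ be an admissible model, $\tau\in\W_{N+1}\setminus\{\Xi\}$, $j\in\{1,2\}$, $s,t_z\in I$ and $[h]_s\le1$. Then
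  \begin{equation}\label{eq:variation}
    |\langle\Pi^{(j)}_z\tau,\phi^\lambda_z\rangle|\le C(1+\|Z\|_{N,I'})^C\,\lambda^{|\tau|+\kappa}\,r(z)^{-j(1-\kappa)}.
  \end{equation}
  Furthermore, if $(\bar Z,\bar h)$ is a second such pair, then $\Pi^{(j)}_z\tau-\bar\Pi^{(j)}_z\tau$ satisfies the same bound with the prefactor
  $C(1+\|Z\|_{N,I'}+\|\bar Z\|_{N,I'})^C\big(\|Z;\bar Z\|_{N,I'}+[h-\bar h]_s\big)$.
\end{theorem}

Before the proof we record three facts which follow from the definitions by induction. First, $\tilde w_j(\I_k\tau)=\tilde w_j(\tau)+2-|k|$ for $\tau\neq\Xi$, and $\tilde w_j$ of a product is the minimum of $\sum_i\tilde w_{j_i}$ of the factors over $\sum_ij_i=j$. Secondly, if $\sigma$ occurs in $\Gamma_{yz}\tau$ and $\tau\neq\Xi$, then $\sigma\neq\Xi$ and the leaves of $\sigma$ are among those of~$\tau$. Therefore
\begin{equation}\label{eq:wGamma}
  \tilde w_j(\sigma)+|\tau|-|\sigma|\ge\tilde w_j(\tau).
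\end{equation}
Thirdly, let $j\ge1$. Then $g^{(j)}_z\tau$ vanishes in a neighbourhood of $\{t\le s\}$, because $K$ vanishes for negative times. Moreover, in every term of $g_z^{(j)}\tau$ and $A_z^{(j)}\tau$ at least one branch of $\tau$ has been replaced by a polynomial. For $\tau\in\W_{N+1}\setminus\{\Xi\}$ they thus take values in the span of $\1$ and $\W_N\setminus\{\Xi\}$. Since $\Gamma$ on $\W_{N+1}$ is controlled by $\|Z\|_N$ through multiplicativity, only $\|Z\|_N$ enters the proof.

\begin{proof}[Proof of Theorem~\ref{thm:variation}]
  Implicit constants are polynomial in $\|Z\|_N$, and we write $r=r(z)$. We say that a family $(F_z)_{t_z>s}$ of modelled distributions of level $\beta$ has \emph{weight} $w$ if, for some $c\in(0,\frac12]$ and all $y,y'\in Q(z,cr)$,
  \begin{equation}\label{eq:weight}
    |F_z(y)|_a\lesssim r^{w-a},\qquad|F_z(y')-\Gamma_{y'y}F_z(y)|_a\lesssim r^{w-\beta}|y'-y|^{\beta-a}.
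  \end{equation}
  In Steps~1--3 we prove, by induction over the number of edges, that
  \begin{equation}\label{eq:claim}
    g^{(j)}_z\tau\ \text{ has weight }\ \tilde w_j(\tau)\qquad\text{for }j\le2\text{ and }\tau\in(\W_{N+1}\setminus\{\Xi\})\cup\textstyle\bigcup_k\I_k\W_N.
  \end{equation}
  The constant $c$ is decreased finitely many times in this induction.\smallskip

  \textit{Step~1: Leaves and products.} For $j=0$ we have $g^{(0)}_z\tau=\Gamma_{\cdot z}\tau$, which has weight $|\tau|$ at every level. For a leaf, $g^{(1)}_z\I_k\Xi$ is the Taylor lift of $\partial^kK*h$ and $g^{(2)}_z\I_k\Xi=0$. Hence \eqref{eq:claim} follows from $[h]_s\le1$ and Taylor's formula. Weights add under products. To see this, rescale $Q(z,cr)$ to unit size and multiply the component of degree $a$ by $r^{a}$, which preserves the bounds on~$\Gamma$, and apply~(F2). So \eqref{eq:claim} holds for a tree~\eqref{eq:tree} once it holds for its branches $\I_{k_i}\tau_i$.\smallskip

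  \textit{Step~2: Reconstruction.} Suppose that \eqref{eq:claim} holds on $\W_{N'}\setminus\{\Xi\}$ for some $N'\le N+1$. Let $\tau$ be in this set and $j\ge1$. Put $F=g^{(j)}_z\tau$, $w=\tilde w_j(\tau)$ and $P^{(j)}_z\tau:=\Rec F$. For $t_z>s$, let $\chi$ be a cutoff function at scale $r$ which equals one on $Q(z,cr/4)$ and is supported in $Q(z,cr/2)$. The product $\hat\chi F$ has weight~$w$. Its norm as a modelled distribution on the whole space is $\lesssim r^{w-\gamma}$. Indeed, two points which are not both in $Q(z,cr)$ only contribute if their distance is at least $cr/2$, and then the first bound in \eqref{eq:weight} suffices. By (F1),
  \begin{equation}\label{eq:local}
    |\langle P^{(j)}_z\tau-\Pi_zF(z),\phi^\lambda_z\rangle|\lesssim\lambda^\gamma r^{w-\gamma},\qquad\lambda\le cr/4.
  \end{equation}
  In particular, $|\langle P^{(j)}_z\tau,\phi^{cr/4}_z\rangle|\lesssim r^w$.

  We now pass to larger scales. Let $z$ be arbitrary and $r(z)\lesssim\lambda\le1$. Let $\psi$ be supported within a bounded distance of $z$ and suppose that, for every $D$ and up to the order of the test functions,
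  \begin{equation}\label{eq:psi}
    |\partial^n\psi(y)|\lesssim_D\lambda^{-d-2-|n|}(1+|y-z|/\lambda)^{-D}\qquad\text{for }t_y>s.
  \end{equation}
  We claim that
  \begin{equation}\label{eq:global}
    |\langle P^{(j)}_z\tau,\psi\rangle|\lesssim\lambda^{\tilde w_j(\tau)}.
  \end{equation}
  Take a Whitney partition of unity $(\omega_y)$ of $\{t>s\}$, where $\omega_y$ is supported in $Q(y,cr(y)/4)$ and $|\partial^n\omega_y|\lesssim r(y)^{-|n|}$. Group the centres $y$ according to the dyadic sizes $L$ of $\lambda+|y-z|$ and $\nu$ of~$r(y)$. Then $\lambda\lesssim L\lesssim1$ and $\nu\lesssim L$, and each group has $\lesssim(L/\nu)^d$ elements. For every $D$, the function $\psi\omega_y$ is a rescaled test function on $Q(y,cr(y)/4)$, multiplied by a factor $\lesssim(\nu/\lambda)^{d+2}(L/\lambda)^{-D}$. By~\eqref{eq:base} we have $P^{(j)}_z\tau=P^{(j)}_y\Gamma_{yz}\tau$. Applying the bound after \eqref{eq:local} at the point $y$, and summing over the trees $\sigma$ that occur in $\Gamma_{yz}\tau$, we get
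  \begin{equation*}
    |\langle P^{(j)}_z\tau,\psi\rangle|\lesssim\sum_\sigma\sum_{L}\sum_{\nu\lesssim L}\lambda^{-d-2}(L/\lambda)^{-D}\,L^{d+|\tau|-|\sigma|}\,\nu^{2+\tilde w_j(\sigma)}
    \lesssim\sum_L(L/\lambda)^{d+2-D}L^{\tilde w_j(\tau)}.
  \end{equation*}
  The sum over $\nu$ converges because $\tilde w_j(\sigma)>-2$, and afterwards we used~\eqref{eq:wGamma}. For large $D$ this proves~\eqref{eq:global}. The hyperplane $\{t=s\}$ does not contribute, since $P^{(j)}_z\tau$ vanishes near it.\smallskip

  \textit{Step~3: Integration.} In the setting of Step~2, let $N'\le N$ and $t_z>s$. By \eqref{eq:g} we have $g^{(j)}_z\I_k\tau=\mathscr{D}^k\K F$, so it suffices to show that $\K F$ has weight $w+2$. We write $\K F=\K(\hat\chi F)+\K(F-\hat\chi F)$.

  By (F3), the first term has norm $\lesssim r^{w-\gamma}$ at level $\gamma+2$, which is the second bound in~\eqref{eq:weight}. This term vanishes at the point $z-(c^2r^2,0)$, which lies earlier than the support of~$\chi$. Comparing with this point gives the first bound.

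  On $Q(z,cr/8)$, the second term is the Taylor lift of the smooth function $K*((1-\chi)P^{(j)}_z\tau)$. Its $n$-th derivative at $y$ is the pairing of $P^{(j)}_z\tau$ with $(1-\chi)\,\partial^nK(y-\cdot)$. On $\{t>s\}$ this involves $K(t,x)$ only for $t\lesssim r^2$ and $|(t,x)|\gtrsim r$. We have $|\partial^nK(t,x)|\lesssim|(t,x)|^{-d-|n|}$ for all $n$, and $K$ vanishes to infinite order at $t=0$ if $x\neq0$. Taylor's formula in $t$ therefore gives, in this region,
  \begin{equation*}
    |\partial^nK(t,x)|\lesssim_D r^{-d-|n|}(1+|x|/r)^{-D}.
  \end{equation*}
  Hence $r^{|n|-2}(1-\chi)\,\partial^nK(y-\cdot)$ satisfies \eqref{eq:psi} with $\lambda=r$. By \eqref{eq:global}, the $n$-th derivative is $\lesssim r^{w+2-|n|}$. So the second term has weight $w+2$ as well, and \eqref{eq:claim} is proved.\smallskip

  \textit{Step~4: Recentring.} We have $A^{(0)}_z=\mathrm{Id}$, and $A^{(j)}_z=0$ if $j\ge1$ and $t_z\le s$. For $t_z>s$, \eqref{eq:claim} and \eqref{eq:kappa} give $|(g^{(i)}_z\sigma)(z)|_a\lesssim r^{|\sigma|-a-i\mu}$. Bounds of this form are stable under products and compositions. By induction in \eqref{eq:A},
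  \begin{equation}\label{eq:Abound}
    |A^{(j)}_z\tau|_a+|S^{(j)}_z\tau|_a\lesssim r^{|\tau|-a-j\mu}.
  \end{equation}
  With $P^{(0)}_z:=\Pi_z$ we have $\Pi^{(j)}_z\tau=\sum_{i=0}^jP^{(i)}_zA^{(j-i)}_z\tau$.

  Suppose first that $\lambda\ge cr/4$. By \eqref{eq:global} and \eqref{eq:Abound}, a tree $\sigma$ in $A_z^{(j-i)}\tau$ contributes
  \begin{equation*}
    \lesssim\lambda^{|\sigma|-i\mu}\,r^{|\tau|-|\sigma|-(j-i)\mu}\lesssim\lambda^{|\tau|}r^{-j\mu},
  \end{equation*}
  because $|\sigma|\le|\tau|$. Suppose next that $\lambda<cr/4$. If $t_z<s$, the pairing vanishes. Otherwise, \eqref{eq:local} and \eqref{eq:Abound} yield
  \begin{equation*}
    |\langle\Pi^{(j)}_z\tau-\Pi_zS^{(j)}_z\tau,\phi^\lambda_z\rangle|\lesssim\lambda^\gamma r^{|\tau|-\gamma-j\mu}.
  \end{equation*}
  By (c), $S^{(j)}_z\tau$ only has components of degree $a\ge|\tau|+\kappa$, and each of them contributes $\lesssim\lambda^ar^{|\tau|-a-j\mu}$. In all cases the pairing is $\lesssim\lambda^{|\tau|}(\lambda/r)^\kappa r^{-j\mu}$. This implies \eqref{eq:variation}, as $\kappa+j\mu\le j(1-\kappa)$.\smallskip

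  \textit{Step~5: Two models.} Let $\delta>\|Z;\bar Z\|_N+[h-\bar h]_s$. Regard every scalar quantity $b$ above, together with its counterpart $\bar b$, as an element of $\R^2$ with the componentwise product and the norm $|b|+|\bar b|+\delta^{-1}|b-\bar b|$. This norm is submultiplicative. With respect to it, the pair of impulses has size at most~$3$, the pair of models has size at most $1+\|Z\|_N+\|\bar Z\|_N$, and the Lipschitz versions of (F1)--(F3) state that these results hold for pairs. Steps~1--4 only use (F1)--(F3), the triangle inequality, submultiplicativity, and identities which hold for both members of a pair. They therefore give \eqref{eq:variation} in this norm, which is the second assertion.
\end{proof}

\section{It\^o integrals as models}\label{sec:lift}

Let $(\Omega,\mathcal{F},(\mathcal{F}_t)_{t\in[0,T]},\P)$ be a filtered probability space satisfying the usual conditions, and let $W$ be a cylindrical Wiener process on a separable Hilbert space $H$ with orthonormal basis~$(e_i)$. We fix a bounded operator $B$ from $H$ into a Sobolev space over $\T^d$ of arbitrary, possibly negative, order. The noise $B\dot W$ is the part of the unperturbed additive noise that depends on~$W$. The main cases are $B=0$, and $B=\mathrm{Id}$ on $L^2(\T^d)$.

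Let $(\mathfrak{g}_i)$ be independent standard Gaussian variables. An operator $G\colon H\to\mathcal{C}^\eta$ is radonifying if $\sum_i\mathfrak{g}_iGe_i$ converges in mean square. For such an operator we set
\begin{equation*}
  \|G\|_\eta:=\E\Big[\big\|\textstyle\sum_i\mathfrak{g}_iGe_i\big\|_{\mathcal{C}^\eta}^2\Big]^{\frac12}+\displaystyle\sup_{\|\fb\|\le1}\Big|\sum_i\fb(Ge_i,Be_i)\Big|.
\end{equation*}
Here $\fb$ runs through the bilinear forms with a smooth kernel, and $\|\fb\|$ is the norm on $\mathcal{C}^\eta\times\mathcal{C}^\eta$. The second term measures the cross-covariance $GB^*$ and is absent if $B=0$. For all such forms,
\begin{equation}\label{eq:trace}
  \Big|\sum_i\fb(Ge_i,G'e_i)\Big|\le\|\fb\|\,\|G\|_\eta\|G'\|_\eta,\qquad\Big|\sum_i\fb(Ge_i,Be_i)\Big|\le\|\fb\|\,\|G\|_\eta.
\end{equation}

\begin{definition}
  An \textit{integrand} is a predictable process $G$ of radonifying operators such that $\|G\|_{(q)}:=\big(\E\int_0^T\|G_t\|_\eta^q\dd t\big)^{1/q}$ is finite for every $q<\infty$. A \textit{background} is an $\mathcal{F}_0$-measurable admissible model whose seminorms have moments of all orders.
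\end{definition}

Let $\rho$ be a smooth function with integral one, supported in $\{1\le t\le2,\ |x|\le1\}$, and let $\rho_\eps$ be its parabolic rescaling. Put $\iota^\eps_sv:=\rho_\eps*(\delta_s\otimes v)$. Given backgrounds $\hat Z_\eps$, $\eps\in(0,1]$, and an integrand $G$, we define
\begin{equation*}
  \xi_\eps[G]:=\rho_\eps*\big((B+G)\dot W\big)=\int_0^T\iota^\eps_s(B+G_s)\dd W_s,\qquad Z_\eps[G]:=\Tr_{\xi_\eps[G]}\hat Z_\eps.
\end{equation*}

\begin{example}\label{ex:bphz}
  Let $\hat Z_\eps$ be the $\ell_\eps$-lift of smooth $\mathcal{F}_0$-measurable noises $(\zeta^\eps,\hat\xi^\eps)$. By Proposition~\ref{prop:translation}~(iii), $Z_\eps[G]$ is the $\ell_\eps$-lift of $(\zeta^\eps,\hat\xi^\eps+\xi_\eps[G])$, so the renormalisation constants do not depend on~$G$. If $B=\mathrm{Id}$ and $\hat\xi^\eps$ is the mollification of an independent white noise living outside $[0,T]$, then $\hat\xi^\eps+\xi_\eps[0]$ is mollified space-time white noise. With the BPHZ choice of $\ell_\eps$, the convergence of $Z_\eps[0]$ is then the subject of \cite{Hairer2014,CH,HS}.
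\end{example}

We come to the main result. Convergence of models in $L^p$ refers to all the distances $\|\cdot\,;\cdot\|_I$.

\begin{theorem}\label{thm:main}
  Let $\eta$ satisfy the power counting condition~\eqref{eq:P}, and suppose that the models $Z_\eps[0]$ are bounded in every $L^p(\Omega)$ and converge there as $\eps\to0$. Then, for every integrand~$G$, the models $Z_\eps[G]$ converge in every $L^p(\Omega)$ to an admissible model $Z_0[G]$.

  Furthermore, let $\bar Z_\eps[\cdot]$ be a second such family, built from the same $B$ and from possibly different backgrounds and mollifier. For every $p<\infty$ and every compact interval $I$ there are $q,C<\infty$ and a compact interval $I'$ such that
  \begin{equation}\label{eq:main}
    \big\|\,\|Z_\eps[G]\|_I\big\|_{L^p}\le CM^C,\qquad\big\|\,\|Z_\eps[G];\bar Z_{\bar\eps}[\bar G]\|_I\big\|_{L^p}\le CM^C\,\mathfrak{d}
  \end{equation}
  for all integrands $G,\bar G$ and all $\eps,\bar\eps\in[0,1]$, where
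  \begin{align*}
    M&:=1+\|G\|_{(q)}+\|\bar G\|_{(q)}+\big\|\,\|Z_\eps[0]\|_{I'}+\|\bar Z_{\bar\eps}[0]\|_{I'}\big\|_{L^q},\\
    \mathfrak{d}&:=\|G-\bar G\|_{(q)}+\big\|\,\|Z_\eps[0];\bar Z_{\bar\eps}[0]\|_{I'}\big\|_{L^q}+(\eps\vee\bar\eps)^\kappa.
  \end{align*}
  In particular, $Z_0[G]$ depends on the approximation only through $Z_0[0]$.
\end{theorem}

The proof needs two lemmas. The first one shows that the increments of an It\^o integral are impulses of bounded size.

\begin{lemma}\label{lem:impulse}
  For $\eps,\bar\eps\in(0,1]$ we have $[\iota^\eps_sv]_s\lesssim\|v\|_{\mathcal{C}^\eta}$ and $[\iota^\eps_sv-\bar\iota^{\bar\eps}_sv]_s\lesssim(\eps\vee\bar\eps)^\kappa\|v\|_{\mathcal{C}^\eta}$, where $\bar\iota$ refers to the second mollifier.
\end{lemma}

\begin{proof}
  Let $\|v\|_{\mathcal{C}^\eta}\le1$ and $Y(t):=K(t-s,\cdot)*v$, so that $K*\iota^\eps_sv=\rho_\eps*Y$. The usual heat kernel estimates give $\|Y(t)\|_{\mathcal{C}^\eta}\lesssim1$ and $|\partial^{n+k}Y|\lesssim r^{\eta_k-|n|}$ for $t>s$. It suffices to show that
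  \begin{equation*}
    |\partial^{n+k}(\rho_\eps*Y-Y)|\lesssim(\eps/r)^\kappa\,r^{\eta_k-|n|}.
  \end{equation*}
  For $t-s\ge4\eps^2$ this follows from the mean value theorem. For $t-s\le4\eps^2$ we put all derivatives on $\rho_\eps$ and get $|\partial^{n+k}\rho_\eps*Y|\lesssim\eps^{\eta_k-|n|}\lesssim r^{\eta_k-|n|}$, so the two terms can be bounded separately.
\end{proof}

The second lemma is the interpolation formula. The variable $\mathbf{h}_s$ in it is not $\mathcal{F}_s$-measurable unless $\mathbf{B}=0$.

\begin{lemma}\label{lem:lindeberg}
  Let $\mathcal{H}$ be a separable Hilbert space, and let $\psi$ be a continuous polynomial on $\mathcal{H}$ whose coefficients are $\mathcal{F}_0$-measurable and have moments of all orders. Let $\mathbf{B}$ and $\mathbf{G}$ take values in the Hilbert--Schmidt operators from $H$ to $\mathcal{H}$, where $\mathbf{B}$ is deterministic and continuous, and $\mathbf{G}$ is predictable and lies in every $L^q(\Omega\times[0,T])$. Put $\mathbf{h}_s:=\int_0^T\mathbf{B}\dd W+\int_0^s\mathbf{G}\dd W$. Then
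  \begin{equation*}
    \E\,\psi(\mathbf{h}_t)-\E\,\psi(\mathbf{h}_0)=\int_0^t\E\sum_iD^2\psi(\mathbf{h}_s)\big(\mathbf{G}_se_i,\ \mathbf{B}_se_i+\tfrac12\mathbf{G}_se_i\big)\dd s.
  \end{equation*}
\end{lemma}

\begin{proof}
  Let $\psi_s$ be the convolution of $\psi$ with the law of $\int_s^T\mathbf{B}\dd W$, and put $\mathbf{x}_s:=\int_0^s(\mathbf{B}+\mathbf{G})\dd W$. Then $\psi_s$ is a polynomial with $\partial_s\psi_s=-\frac12\sum_iD^2\psi_s(\mathbf{B}_se_i,\mathbf{B}_se_i)$. By independence of increments, $D^j\psi_s(\mathbf{x}_s)=\E[D^j\psi(\mathbf{h}_s)\,|\,\mathcal{F}_s]$ for all $j$. Apply It\^o's formula to $\psi_s(\mathbf{x}_s)$ and take expectations. The terms which are quadratic in $\mathbf{B}$ cancel.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  It suffices to prove \eqref{eq:main} for $\eps,\bar\eps>0$. Then $Z_\eps[G]$ is a Cauchy family, it converges because the space of admissible models is complete, and the bounds pass to the limit. We prove \eqref{eq:main} on $\mathcal{T}_N$ by induction over~$N$, simultaneously for all $p$, $I$ and all integrands. Implicit constants are polynomial in~$M$, and $q$ and $I'$ are increased finitely many times.\smallskip

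  \textit{Step~1: The noise.} The Burkholder--Davis--Gundy inequality and H\"older's inequality give, for $q\ge p\ge2$,
  \begin{equation*}
    \|\langle G\dot W,\phi^\lambda_z\rangle\|_{L^p}\lesssim\lambda^{\eta_0-2}\Big\|\Big(\int_{|s-t_z|\le\lambda^2}\|G_s\|_\eta^2\dd s\Big)^{\frac12}\Big\|_{L^p}\lesssim\lambda^{\eta_0-1-\frac2q}\|G\|_{(q)}.
  \end{equation*}
  By Kolmogorov's criterion, the parabolic H\"older norm of $G\dot W$ of any order below $\eta_0-1$ is bounded in $L^p$ by a multiple of $\|G\|_{(q)}$, for large~$q$. By the choice of $\kappa$, the norm of order $(|\Xi|\vee(-2))+\kappa$ of $\rho_\eps*(G\dot W)-\bar\rho_{\bar\eps}*(\bar G\dot W)$ is then $\lesssim\mathfrak{d}$ in~$L^p$. The other trees in $\W_0$ are not affected by translations, so (F4) gives \eqref{eq:main} on $\mathcal{T}_0$. For later use we note that the classical Schauder estimate also yields
  \begin{equation}\label{eq:sup}
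    \big\|\,\|K*\rho_\eps*(G\dot W)-K*\bar\rho_{\bar\eps}*(\bar G\dot W)\|_\infty\big\|_{L^p}\lesssim\|G-\bar G\|_{(q)}+(\eps\vee\bar\eps)^\kappa.
  \end{equation}

  \textit{Step~2: Interpolation.} Suppose that \eqref{eq:main} holds on $\mathcal{T}_N$. Fix $\tau\in\W_{N+1}\setminus\{\Xi\}$, a rescaled test function $\phi^\lambda_z$ and an even integer~$p$. Let $\mathcal{H}$ be a Sobolev space over $\R\times\T^d$ which embeds into~$C^1_b$. For $h\in\mathcal{H}$, let $\Phi(h)$ be the value of $\langle\Pi_z\tau,\phi^\lambda_z\rangle$ in the model $\Tr_h\hat Z_\eps$, and define $\bar\Phi$ in the same way from the second background. Put
  \begin{equation*}
    \Psi(h_1,h_2,h_3,h_4):=\Phi(h_1)-\Phi(h_2)-\bar\Phi(h_3)+\bar\Phi(h_4).
  \end{equation*}
  By Proposition~\ref{prop:translation}~(i), we can apply Lemma~\ref{lem:lindeberg} on $\mathcal{H}^4$ with $\psi=\Psi^p$ and
  \begin{equation*}
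    \mathbf{B}_s=(\iota^\eps_sB,\ \iota^\eps_sB,\ \bar\iota^{\bar\eps}_sB,\ \bar\iota^{\bar\eps}_sB),\qquad\mathbf{G}_s=(\iota^\eps_sG_s,\ 0,\ \bar\iota^{\bar\eps}_s\bar G_s,\ 0).
  \end{equation*}
  Then $\mathbf{h}_s=(\xi_\eps[G\1_{[0,s]}],\,\xi_\eps[0],\,\bar\xi_{\bar\eps}[\bar G\1_{[0,s]}],\,\bar\xi_{\bar\eps}[0])$ and $\Psi(\mathbf{h}_0)=0$.

  For fixed $s$, define random forms on $\mathcal{C}^\eta$ by
  \begin{gather*}
    \fa(v):=D\Phi(\xi_\eps[G\1_{[0,s]}])(\iota^\eps_sv),\qquad\fa^0(v):=D\Phi(\xi_\eps[0])(\iota^\eps_sv),\\
    \fb(v,v'):=D^2\Phi(\xi_\eps[G\1_{[0,s]}])(\iota^\eps_sv,\iota^\eps_sv'),
  \end{gather*}
  and likewise $\bar\fa$, $\bar\fa^0$ and $\bar\fb$. They have smooth kernels, since $\iota^\eps_s$ is smoothing. By Proposition~\ref{prop:translation}~(ii), $\fa(v)$ and $\frac12\fb(v,v)$ are the first and second variation of the model $Z_\eps[G\1_{[0,s]}]$ under the impulse $\iota^\eps_sv$. The induction hypothesis applies to the integrands $G\1_{[0,s]}$ and $\bar G\1_{[0,s]}$, uniformly in~$s$. Set $\Lambda:=\lambda^{|\tau|+\kappa}$ and $\pi_s:=(|t_z-s|\wedge1)^{-(1-\kappa)/2}$. Theorem~\ref{thm:variation}, Lemma~\ref{lem:impulse} and polarisation give the following bounds in $L^{2p}(\Omega)$:
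  \begin{equation}\label{eq:forms}
  \begin{aligned}
    \|\bar\fa\|&\lesssim\Lambda\pi_s,&\qquad\|\fa-\bar\fa\|+\|\fa^0-\bar\fa^0\|&\lesssim\mathfrak{d}\,\Lambda\pi_s,\\
    \|\bar\fb\|&\lesssim\Lambda\pi_s^2,&\|\fb-\bar\fb\|&\lesssim\mathfrak{d}\,\Lambda\pi_s^2.
  \end{aligned}
  \end{equation}

  \textit{Step~3: The moment bound.} At the point $\mathbf{h}_s$ we have, for $e\in H$,
  \begin{align*}
    D\Psi(\mathbf{G}_se)&=(\fa-\bar\fa)(G_se)+\bar\fa((G_s-\bar G_s)e),\\
    D\Psi(\mathbf{B}_se)&=(\fa-\bar\fa-\fa^0+\bar\fa^0)(Be),\\
    D^2\Psi(\mathbf{G}_se,\mathbf{B}_se+\tfrac12\mathbf{G}_se)&=\fb(G_se,Be+\tfrac12G_se)-\bar\fb(\bar G_se,Be+\tfrac12\bar G_se).
  \end{align*}
  With $n_s:=1+\|G_s\|_\eta+\|\bar G_s\|_\eta$, put
  \begin{align*}
    R_1(s)&:=n_s\big(\|\fa-\bar\fa\|+\|\fa^0-\bar\fa^0\|+\|\bar\fa\|\,\|G_s-\bar G_s\|_\eta\big),\\
    R_2(s)&:=n_s^2\big(\|\fb-\bar\fb\|+\|\bar\fb\|\,\|G_s-\bar G_s\|_\eta\big).
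  \end{align*}
  We have $D^2\psi=p(p-1)\Psi^{p-2}D\Psi\otimes D\Psi+p\Psi^{p-1}D^2\Psi$. By \eqref{eq:trace}, the sum over $i$ in Lemma~\ref{lem:lindeberg} is therefore bounded by a multiple of $|\Psi|^{p-2}R_1^2+|\Psi|^{p-1}R_2$. Hence the finite number $m:=\sup_{s\le T}\|\Psi(\mathbf{h}_s)\|_{L^p}$ satisfies
  \begin{equation*}
    m^p\lesssim m^{p-2}\int_0^T\|R_1(s)\|_{L^p}^2\dd s+m^{p-1}\int_0^T\|R_2(s)\|_{L^p}\dd s.
  \end{equation*}
  The function $s\mapsto\pi_s^2$ is bounded in $L^{1+\kappa}([0,T])$, uniformly in~$z$. By \eqref{eq:forms} and H\"older's inequality with $q$ large, the two integrals are $\lesssim\mathfrak{d}^2\Lambda^2$ and $\lesssim\mathfrak{d}\Lambda$, respectively. Thus $m\lesssim\mathfrak{d}\Lambda$. Taking $s=T$ we obtain
  \begin{equation}\label{eq:moment}
    \big\|\big\langle\big(\Pi_\eps[G]-\Pi_\eps[0]-\bar\Pi_{\bar\eps}[\bar G]+\bar\Pi_{\bar\eps}[0]\big)_z\tau,\ \phi^\lambda_z\big\rangle\big\|_{L^p}\lesssim\mathfrak{d}\,\lambda^{|\tau|+\kappa}.
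  \end{equation}

  \textit{Step~4: Conclusion.} The maps $\Gamma$ and their differences are controlled on $\W_{N+1}$ by the induction hypothesis and multiplicativity. The grid of mesh $2^{-i}$ has $\lesssim2^{i(d+2)}$ points in a bounded set. If $p\kappa>d+2$, we can thus sum the $p$-th powers of \eqref{eq:moment}, and find that the supremum in (F5) for the combination in \eqref{eq:moment} is $\lesssim\mathfrak{d}$ in~$L^p$. The supremum for $\Pi_\eps[0]-\bar\Pi_{\bar\eps}[0]$ is $\lesssim\mathfrak{d}$ by definition, so the same holds for $\Pi_\eps[G]-\bar\Pi_{\bar\eps}[\bar G]$. Choosing $\bar G=0$ and using $\mathfrak{d}\lesssim M$, we also bound the supremum for $\Pi_\eps[G]$, and by symmetry that for $\bar\Pi_{\bar\eps}[\bar G]$. Now (F5), (F4) and H\"older's inequality give \eqref{eq:main} on $\mathcal{T}_{N+1}$. Since $\W$ is finite, the proof is complete.
\end{proof}

\begin{remark}
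  If $B=0$, we may take $\hat Z_\eps=Z$ for any deterministic admissible model~$Z$, and the hypothesis of Theorem~\ref{thm:main} on $Z_\eps[0]$ holds trivially. The theorem then defines a translation $\Tr_{G\dot W}Z$ which is locally Lipschitz continuous in the pair $(Z,G)$. This is the space-time counterpart of the joint lift of a rough path and a martingale.
\end{remark}

\section{Singular SPDEs with It\^o noise}\label{sec:spde}

We now let the integrand depend on the solution and consider
\begin{equation}\label{eq:ito}
  \partial_tu=\Delta u+\sum_{l\ge0}F_l(u,\nabla u)\,\zeta_l+\hat\xi+\big(B+\Sigma_t(u)\big)\dot W,\qquad u(0)=u_0.
\end{equation}
The $F_l$ are smooth in $u$ and polynomial in $\nabla u$, and also polynomial in $u$ if $\alpha<0$. We require that $(l;k_1,\dots,k_J)$ is a node type whenever the derivative of $F_l$ with respect to $\partial^{k_1}u,\dots,\partial^{k_J}u$ does not vanish identically. Throughout this section we assume \eqref{eq:P} and
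\begin{equation}\label{eq:restart}
  |\tau|>-2\qquad\text{for all }\tau\in\W\setminus\{\Xi\}.
\end{equation}
This is the usual condition under which the pathwise solution can be evaluated and restarted at fixed times. It holds whenever $\alpha>0$, and also for the $\Phi^4_3$ equation. We fix $\bar\alpha<\alpha$ close to $\alpha$, put $\X:=\mathcal{C}^{\bar\alpha}$ with norm $\|\cdot\|$, and fix $u_0\in\X$.

\subsection{The pathwise solution map}

Let $\|Z\|_*:=\|Z\|_I+\|K*\Pi\Xi\|_{C([0,T];\X)}$ for a sufficiently large interval $I$, and define $\|Z;\bar Z\|_*$ accordingly. We use the following two results from the pathwise theory.
\begin{enumerate}[label=(S\arabic*)]
  \item (Theorem~7.8, Proposition~7.11, Corollary~7.12 and Section~9.4 in \cite{Hairer2014}, with the Lipschitz bound for compositions from \cite{HP}.) For every admissible model with $K*\Pi\Xi\in C([0,T];\X)$, equation \eqref{eq:spde} has a maximal pathwise solution $u=\mathcal{S}(Z)$. It is continuous with values in $\X$, and either it exists on $[0,T]$ or its norm explodes. Given $M$ and $R$, there is a constant $C$ with the following property. If $\|Z\|_*,\|\bar Z\|_*\le M$, $C\|Z;\bar Z\|_*\le1$ and $\|u\|\le R$ on $[0,t]$, then $\bar u=\mathcal{S}(\bar Z)$ exists on $[0,t]$ and $\|u-\bar u\|\le C\|Z;\bar Z\|_*$ there.
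  \item (\cite{BCCH}.) If $Z$ is the renormalised model of smooth noises $(\zeta,\xi)$ with constants $\ell$, then $\mathcal{S}(Z)$ is the classical solution of $\partial_tu=\Delta u+F^\ell(u,\zeta)+\xi$. Here $F^\ell$ is the sum of $\sum_lF_l\zeta_l$ and of local counterterms determined by~$\ell$.
\end{enumerate}

We work in the setting of Example~\ref{ex:bphz}, with renormalised models in the sense of~\cite{BHZ}. We assume that the equation can be renormalised when $\Sigma=0$. This means that $Z_\eps[0]$ is bounded and converges in every $L^p(\Omega)$, also with respect to $\|\cdot\|_*$. By \eqref{eq:sup}, the bounds \eqref{eq:main} then hold with $\|\cdot\|_*$ added on both sides.

For an integrand $G$ and $\eps\in[0,1]$, set $u_\eps[G]:=\mathcal{S}(Z_\eps[G])$. For $R>\|u_0\|$, let $\chi_R$ be a Lipschitz function with values in $[0,1]$ which equals one on $[0,R]$ and zero on $[R+1,\infty)$. Put
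\begin{equation*}
  v^R_\eps[G](t):=\chi_R\Big(\sup_{s\le t}\|u_\eps[G](s)\|\Big)\,u_\eps[G](t),
\end{equation*}
with the value zero after an explosion. This process is continuous and bounded by $R+1$, and it agrees with $u_\eps[G]$ until its norm reaches~$R$. By (S1),
\begin{equation}\label{eq:lip}
  \sup_{t\le T}\|v^R_\eps[G](t)-v^R_{\bar\eps}[\bar G](t)\|\le C_{M}\|Z_\eps[G];Z_{\bar\eps}[\bar G]\|_*\quad\text{if }\ \|Z_\eps[G]\|_*+\|Z_{\bar\eps}[\bar G]\|_*\le M.
\end{equation}
The process $v^R_\eps[G]$ is adapted, and for every stopping time $\theta$ we have
\begin{equation}\label{eq:causal}
  v^R_\eps[G]=v^R_\eps[G\1_{[0,\theta]}]\qquad\text{on }[0,\theta].
\end{equation}
For $\eps>0$ both statements follow from (S2) and the support of~$\rho$. They pass to $\eps=0$ because $v^R_\eps[G]\to v^R_0[G]$ uniformly in probability, by \eqref{eq:lip} and Theorem~\ref{thm:main}.

\subsection{Existence and uniqueness of solutions}

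Let $\Sigma$ map $\Omega\times[0,T]\times\X$ to the radonifying operators from $H$ to $\mathcal{C}^\eta$. We assume that $\Sigma(u)$ is predictable for each $u\in\X$, and that for every $R$ there is a deterministic constant $L_R$ with
\begin{equation}\label{eq:Sigma}
  \|\Sigma_t(u)\|_\eta\le L_R,\qquad\|\Sigma_t(u)-\Sigma_t(\bar u)\|_\eta\le L_R\|u-\bar u\|\qquad\text{for }\|u\|,\|\bar u\|\le R.
\end{equation}

\begin{definition}
  A \textit{solution} of \eqref{eq:ito} is a continuous adapted $\X$-valued process $u$, which exists on $[0,T]$ or up to a time at which its norm explodes, such that for every $R>\|u_0\|$
  \begin{equation*}
    u=\mathcal{S}\big(Z_0[\Sigma(u)\1_{[0,\theta_R]}]\big)\quad\text{on }[0,\theta_R],\qquad\text{where }\ \theta_R:=T\wedge\inf\{t:\|u(t)\|\ge R\}.
  \end{equation*}
\end{definition}

\begin{theorem}\label{thm:spde}
  Under the assumptions of this section, equation \eqref{eq:ito} has a unique solution~$u$. Moreover, let $u^\eps$ be the classical solution of
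  \begin{equation}\label{eq:approx}
    \partial_tu^\eps=\Delta u^\eps+F^{\ell_\eps}(u^\eps,\zeta^\eps)+\hat\xi^\eps+\rho_\eps*\big((B+\Sigma(u^\eps))\dot W\big),\qquad u^\eps(0)=u_0,
  \end{equation}
  with the same counterterms as for $\Sigma=0$. Then $\sup_{t\le\theta_R}\|u^\eps(t)-u(t)\|\to0$ in probability for every~$R$.
\end{theorem}

We have no integrability for the constant $C_M$ in \eqref{eq:lip} as a function of the model, and the seminorms of the model are not adapted. The proof therefore uses a Gronwall argument in probability.

\begin{proof}
  \textit{Step~1: Stability.} Fix $R$. Let $v,\bar v$ be continuous adapted processes bounded by a fixed constant, and let $\vartheta\le T$ be a stopping time. Suppose that, for some $\eps,\bar\eps\in[0,1]$,
  \begin{equation}\label{eq:fixed}
    v=v^R_\eps[\Sigma(v)]\quad\text{and}\quad\bar v=v^R_{\bar\eps}[\Sigma(\bar v)]\qquad\text{on }[0,\vartheta].
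  \end{equation}
  Put $D_t:=\sup_{s\le t\wedge\vartheta}\|v(s)-\bar v(s)\|$, so that $D_0=0$. We show that $D_T\to0$ in probability as $\eps,\bar\eps\to0$, uniformly over such processes, and that $D_T=0$ if $\eps=\bar\eps=0$.

  Let $\theta\le\vartheta$ be a stopping time, and apply Theorem~\ref{thm:main} with $p=1$ to the bounded integrands $\Sigma(v)\1_{[0,\theta]}$ and $\Sigma(\bar v)\1_{[0,\theta]}$. Together with \eqref{eq:lip}, \eqref{eq:causal}, \eqref{eq:Sigma} and Markov's inequality, this gives
  \begin{equation}\label{eq:weak}
    \P(D_\theta\ge a)\le\frac CM+\frac{C_M}a\bigg(\Big(\E\int_0^\theta D_t^q\dd t\Big)^{\frac1q}+\mathfrak{e}\bigg)\qquad\text{for all }a,M>0.
  \end{equation}
  Here $\mathfrak{e}$ depends only on $\eps$ and $\bar\eps$, tends to zero with them, and vanishes if $\eps=\bar\eps=0$.

  Fix $a>0$ and $\delta\in(0,1)$. Put $a_i:=a\delta^{i/q}$, and let $\sigma_i$ be the first time at which $D$ reaches $a_i$, with $\sigma_i=\infty$ if it does not. Then $\sigma_{i+1}\le\sigma_i$. For $\theta:=\sigma_i\wedge(\sigma_{i+1}+\delta)\wedge\vartheta$ we have
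  \begin{equation*}
    \int_0^\theta D_t^q\dd t\le Ta_{i+1}^q+\delta a_i^q=(T+1)\,\delta\,a_i^q.
  \end{equation*}
  The event $\Omega_i:=\{\sigma_i<\infty,\ \sigma_i\le\sigma_{i+1}+\delta\}$ is contained in $\{D_\theta\ge a_i\}$, so \eqref{eq:weak} bounds its probability. Let $n:=\lceil2T/\delta\rceil$. On $\{D_T\ge a\}$ all the $\sigma_i$ lie in $[0,T]$, and so at most $T/\delta$ of the gaps $\sigma_i-\sigma_{i+1}$ exceed~$\delta$. Hence at least half of the events $\Omega_0,\dots,\Omega_{n-1}$ occur there, and
  \begin{equation*}
    \P(D_T\ge a)\le2\max_{i<n}\P(\Omega_i)\le\frac{2C}M+2C_M\Big(\big((T+1)\delta\big)^{\frac1q}+\frac{\mathfrak{e}}{a_n}\Big).
  \end{equation*}
  We let first $\mathfrak{e}\to0$, then $\delta\to0$, and finally $M\to\infty$. This proves both claims.\smallskip

  \textit{Step~2: The truncated equation.} For $\eps>0$, the noise $\xi_\eps[G]$ up to time $t+\eps^2$ depends only on $G\1_{[0,t]}$. By (S2), the equation $v_\eps=v^R_\eps[\Sigma(v_\eps)]$ can thus be solved uniquely in finitely many steps of length~$\eps^2$. Its solution agrees with $u^\eps$ until the norm reaches~$R$. By Step~1, $v_\eps$ converges uniformly in probability to a continuous adapted process~$v^R$. Since these processes are bounded by $R+1$, we have $\|\Sigma(v_\eps)-\Sigma(v^R)\|_{(q)}\to0$ for all~$q$. Theorem~\ref{thm:main} and \eqref{eq:lip} now give $v^R=v^R_0[\Sigma(v^R)]$ on $[0,T]$.\smallskip

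  \textit{Step~3: Removing the truncation.} For $R'>R$, the process $v^{R'}$ satisfies \eqref{eq:fixed} with $\eps=0$ until its norm reaches~$R$. By Step~1, $v^R$ and $v^{R'}$ agree until one of them reaches the norm~$R$, so they reach it at the same time. These processes therefore patch together, and the result is a solution by \eqref{eq:causal}. Any other solution, stopped at its own time $\theta_R$, satisfies \eqref{eq:fixed} up to that time, and Step~1 gives uniqueness in the same way.

  Finally, use Step~2 with $R+1$ in place of $R$. With probability tending to one, $\|v_\eps\|<R+1$ on $[0,\theta_R]$, and then $v_\eps=u^\eps$ on this interval. This proves the convergence.
\end{proof}

Since the solution is the pathwise solution for a model, every pathwise a priori bound applies to it.

\begin{corollary}\label{cor:global}
  Suppose in addition that $\|\Sigma\|_\eta$ is bounded, and that $\mathcal{S}(Z)$ does not explode if $Z$ is a limit in $\|\cdot\|_*$ of $\ell_\eps$-lifts of smooth noises. Then the solution of \eqref{eq:ito} exists on all of $[0,T]$.
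\end{corollary}

\begin{proof}
  Let $G$ equal $\Sigma(u)$ on the predictable set $\bigcup_R[0,\theta_R]$ and zero elsewhere. This is an integrand, and $Z_0[G]$ is almost surely a limit of $\ell_\eps$-lifts along a subsequence. Hence $\mathcal{S}(Z_0[G])$ is bounded on $[0,T]$. By \eqref{eq:causal} it agrees with $u$ on every interval $[0,\theta_R]$.
\end{proof}

\section{Examples and optimality}\label{sec:examples}

We evaluate the power counting condition for three families of equations. A number followed by a minus sign stands for a slightly smaller number.

\begin{example}[Generalised parabolic Anderson model]\label{ex:pam}
  Consider
  \begin{equation}\label{eq:pam}
    \partial_tu=\Delta u+g(u)\zeta+\sigma(u)\dot W
  \end{equation}
  with $g$ smooth and $|\Xi_1|=a-2$, where $a\in(0,1)$ is arbitrary. Let $\eta<0$ and choose $|\Xi|\in(-2,\eta-1)$. If $a+2\eta>0$, induction shows that every branch satisfies $w_j\ge j\eta$, and so every tree other than $\Xi$ satisfies $w_j\ge a-2+j\eta$. Thus \eqref{eq:P} holds for $\eta>-a/2$. For white noise $\zeta$ on $\T^2$ we have $a=1-$, and the condition is $\eta>-\frac12$.

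  Take $B=0$ and $\hat\xi=0$, and let the spatial covariance of $W$ be bounded in absolute value by a multiple of $|x-y|^{-b}$ with $0\le b<a$. Multiply a Gaussian field with this covariance by a bounded function $f$ and test it at scale~$\lambda$. The variance is $\lesssim\|f\|_\infty^2\lambda^{-b}$. By Kolmogorov's criterion, multiplication by $f$ has norm $\|\cdot\|_\eta\lesssim\|f\|_\infty$ for $\eta<-b/2$. Hence Theorem~\ref{thm:spde} applies to \eqref{eq:pam} for every locally Lipschitz function $\sigma$, as soon as the renormalised models of $\zeta$ converge. The same holds for systems.
\end{example}

\begin{example}[The $\Phi^4$ equation]\label{ex:phi4}
  Let $F_0(u)=-u^3$ and $|\Xi|=\alpha-2$ with $\alpha\in(-1,0)$. For $\eta<0$ we have $w_j(\tau)=|\tau|+j(\eta-\alpha)$ whenever this number is finite, and it is smallest for $\tau=(\I\Xi)^3$. So Theorem~\ref{thm:main} holds in the whole subcritical range, provided that
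  \begin{equation*}
    \eta>\max\{-2-2\alpha,\ -1-\alpha/2\}.
  \end{equation*}
  For the $\Phi^4_3$ equation we have $\alpha=-\frac12-$, the condition is $\eta>-\frac34$, and \eqref{eq:restart} holds.

  Take $B=\mathrm{Id}$ on $L^2(\T^3)$ and $J_b:=(1-\Delta)^{-b/2}$. This operator is radonifying into $\mathcal{C}^\eta$ for $\eta<b-\frac d2$. For a bounded operator $A$ on $L^2$ we have $\sum_i\fb(J_bAJ_be_i,e_i)=\sum_i\fb(J_bAe_i,J_be_i)$, and so $\|J_bAJ_b\|_\eta\lesssim\|A\|$. Consequently, for $b>\frac34$ and every bounded Lipschitz map $A$ from $\X$ to the bounded operators on $L^2$, the equation
  \begin{equation*}
    \partial_tu=\Delta u-u^3+\infty u+\big(\mathrm{Id}+J_bA(u)J_b\big)\dot W
  \end{equation*}
  has a unique solution. It is global by Corollary~\ref{cor:global} and the pathwise a priori bound of \cite[Theorem~2.1]{MoinatWeber}, which is uniform in the renormalisation constants; see also~\cite{MourratWeber}.
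\end{example}

\begin{example}[Generalised KPZ equation]\label{ex:kpz}
  Let $F_0$ be quadratic in $\nabla u$, let the other $F_l$ depend on $u$ only, and let $\alpha\in(0,1)$ be arbitrary. Take $\eta>0$ and put $b:=\alpha\wedge\eta$. By induction, $w_j(\I\tau)\ge0$ and $w_j(\I_k\tau)\ge b-1$ for $|k|=1$, and every tree other than $\Xi$ satisfies $w_j\ge b-2$. So \eqref{eq:P} holds for every $\eta>0$, and Theorem~\ref{thm:spde} applies. For the KPZ equation itself, with a mollifier that is even in space, the hypothesis of Corollary~\ref{cor:global} on $\mathcal{S}$ is proved in \cite[Section~2]{SS}.
\end{example}

We close by showing that the three thresholds are optimal, even for the usual white noises and for integrands which are independent of~$W$. The endpoint values are left open.

\begin{proposition}\label{prop:sharp}
  Let $B=0$ and $\eta>-1$, and let $\hat Z_\eps$ be the usual renormalised model in one of the following cases:
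  \begin{enumerate}[label=\textup{(\roman*)}]
    \item the $\Phi^4_3$ equation, with $\eta<-\frac34$;
    \item equation \eqref{eq:pam} with white noise $\zeta$ on $\T^2$, with $\eta<-\frac12$ and $|\Xi|\in(-2,\eta-1)$;
    \item the KPZ equation, with $\eta<0$.
  \end{enumerate}
  Then there are integrands $G_L$, $L\in\N$, with $\sup_L\|G_L\|_{(q)}<\infty$ for every $q$, such that
  \begin{equation*}
    \lim_{L\to\infty}\ \liminf_{\eps\to0}\ \E\,\|Z_\eps[G_L]\|^2_{[0,T]}=\infty.
  \end{equation*}
\end{proposition}

\begin{proof}
  Let $K_n(t)$ be the Fourier multiplier of $K(t,\cdot)$ at $n\in\mathbb{Z}^d$. Since $K$ differs from the heat kernel by a smooth function, we have $K_n(t)=e^{-|n|^2t}+O(|n|^{-D})$ for every $D$, uniformly for bounded $t>0$.

  In case (i), let $Y:=K*\hat\xi$ and $a:=-\frac12$. In case (ii), let $Y:=\zeta$ and $a:=-1$. Denote by $Y_n$ the spatial Fourier coefficients of $Y$ and put $c_n(t-s):=\E[Y_n(s)\overline{Y_n(t)}]$. Up to a positive constant factor, $c_n(t)$ equals $|n|^{-2}e^{-|n|^2t}+O(|n|^{-D})$ in case~(i), and it equals $1$ in case~(ii). For small $\delta>0$ put
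  \begin{equation*}
    b_L(t,x):=L^{a-\delta}\sum_{L/4\le|n|\le L/2}Y_n(t)e^{\mathrm{i}n\cdot x}.
  \end{equation*}
  This field has pointwise variance $\lesssim L^{-2\delta}$, so by Bernstein's inequality all moments of $\|b_L(t)\|_\infty$ are bounded uniformly in $L$ and~$t$. In case (iii) put $b_L:=0$. Define a real integrand of rank two by
  \begin{equation*}
    G_Le_1+\mathrm{i}\,G_Le_2:=L^{-\eta}(1+b_L)\,e^{\mathrm{i}Lx_1}.
  \end{equation*}
  It is $\mathcal{F}_0$-measurable. Its frequencies are of size $L$, so $\|G_L\|_{(q)}$ is bounded. The field $U:=K*(G_L\dot W)$ is centred Gaussian given $\mathcal{F}_0$, with
  \begin{equation*}
    \E[U(t,x)^2\,|\,\mathcal{F}_0]=L^{-2\eta}\int_0^t\big|K(t-s,\cdot)*\big((1+b_L(s))e^{\mathrm{i}Lx_1}\big)(x)\big|^2\dd s.
  \end{equation*}
  An index $\eps$ will denote mollification.

  Consider cases (i) and (ii). Odd moments of $Y$ vanish, so only the part of the conditional variance that is linear in $b_L$ contributes to $\E[Y_\eps U_\eps^2]$. Only finitely many Fourier modes are involved. With $n_L:=(L,0,\dots,0)$ we obtain, locally uniformly in $t\in(0,T)$,
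  \begin{equation*}
    \lim_{\eps\to0}\E[Y_\eps U_\eps^2](t,x)=2L^{a-\delta-2\eta}\,\mathrm{Re}\sum_{L/4\le|n|\le L/2}\int_0^t\overline{K_{n_L}(s)}\,K_{n+n_L}(s)\,c_n(s)\dd s\ \gtrsim\ L^{-a-2-2\eta-\delta}
  \end{equation*}
  for large $L$. The exponent is positive if $\delta$ is small.

  In case (i), $Z_\eps[G_L]$ maps the tree $(\I\Xi)^3$ to $(Y_\eps+U_\eps)^3-3C_\eps(Y_\eps+U_\eps)$ with a constant $C_\eps$. This has expectation $3\E[Y_\eps U_\eps^2]$. In case (ii), the tree $\Xi_1(\I\Xi)^2$ has negative degree and
  \begin{equation*}
    Y_\eps U_\eps^2=\Pi_z\big(\Xi_1(\I\Xi+U_\eps(z)\1)^2\big),
  \end{equation*}
  where all moments of $U_\eps(z)$ are bounded uniformly in $L$ and $\eps$, because $\eta>-1$. In case (iii), the image of $(\I_1\Xi)^2$ has expectation $\E(\partial_xU_\eps)^2$, whose limit as $\eps\to0$ is $\gtrsim L^{-2\eta}$. In each case the claim follows by testing against a fixed non-negative function supported in $(0,T)\times\R^d$ and applying the Cauchy--Schwarz inequality.
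\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{BH} I.~Bailleul and M.~Hoshino, \emph{Random models on regularity-integrability structures}, arXiv:2310.10202.

\bibitem{Bruned} Y.~Bruned, \emph{Recursive formulae in regularity structures}, Stoch. Partial Differ. Equ. Anal. Comput. \textbf{6} (2018).

\bibitem{BCCH} Y.~Bruned, A.~Chandra, I.~Chevyrev and M.~Hairer, \emph{Renormalising SPDEs in regularity structures}, J. Eur. Math. Soc. \textbf{23} (2021).

\bibitem{BHZ} Y.~Bruned, M.~Hairer and L.~Zambotti, \emph{Algebraic renormalisation of regularity structures}, Invent. Math. \textbf{215} (2019).

\bibitem{CFG} G.~Cannizzaro, P.~K. Friz and P.~Gassiat, \emph{Malliavin calculus for regularity structures: the case of gPAM}, J. Funct. Anal. \textbf{272} (2017).

\bibitem{CH} A.~Chandra and M.~Hairer, \emph{An analytic BPHZ theorem for regularity structures}, arXiv:1612.08138.

\bibitem{CF} I.~Chevyrev and P.~K. Friz, \emph{Canonical RDEs and general semimartingales as rough paths}, Ann. Probab. \textbf{47} (2019).

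\bibitem{CL} L.~Coutin and A.~Lejay, \emph{Semi-martingales and rough paths theory}, Electron. J. Probab. \textbf{10} (2005).

\bibitem{DOR} J.~Diehl, H.~Oberhauser and S.~Riedel, \emph{A L\'evy area between Brownian motion and rough paths with applications to robust nonlinear filtering and rough partial differential equations}, Stochastic Process. Appl. \textbf{125} (2015).

\bibitem{FHL} P.~K. Friz, A.~Hocquet and K.~L\^e, \emph{Rough stochastic differential equations}, arXiv:2106.10340.

\bibitem{FV} P.~K. Friz and N.~Victoir, \emph{The Burkholder--Davis--Gundy inequality for enhanced martingales}, S\'eminaire de Probabilit\'es XLI, Springer, 2008.

\bibitem{FZK} P.~K. Friz and P.~Zorin-Kranich, \emph{Rough semimartingales and $p$-variation estimates for martingale transforms}, Ann. Probab. \textbf{51} (2023).

\bibitem{GMW} P.~Grazieschi, K.~Matetski and H.~Weber, \emph{Martingale-driven integrals and singular SPDEs}, arXiv:2303.10245.

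\bibitem{Hairer2014} M.~Hairer, \emph{A theory of regularity structures}, Invent. Math. \textbf{198} (2014).

\bibitem{HM} M.~Hairer and J.~Mattingly, \emph{The strong Feller property for singular stochastic PDEs}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{54} (2018).

\bibitem{HP} M.~Hairer and \'E.~Pardoux, \emph{A Wong--Zakai theorem for stochastic PDEs}, J. Math. Soc. Japan \textbf{67} (2015).

\bibitem{HS} M.~Hairer and R.~Steele, \emph{The BPHZ theorem for regularity structures via the spectral gap inequality}, Arch. Ration. Mech. Anal. \textbf{248} (2024).

\bibitem{HW} M.~Hairer and H.~Weber, \emph{Rough Burgers-like equations with multiplicative noise}, Probab. Theory Related Fields \textbf{155} (2013).

\bibitem{Kern} H.~Kern, \emph{A stochastic reconstruction theorem}, arXiv:2107.03867.

\bibitem{LOTT} P.~Linares, F.~Otto, M.~Tempelmayr and P.~Tsatsoulis, \emph{A diagram-free approach to the stochastic estimates in regularity structures}, Invent. Math. \textbf{237} (2024).

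\bibitem{LPT} C.~Liu, D.~J. Pr\"omel and J.~Teichmann, \emph{Stochastic analysis with modelled distributions}, arXiv:1609.03834.

\bibitem{MoinatWeber} A.~Moinat and H.~Weber, \emph{Space-time localisation for the dynamic $\Phi^4_3$ model}, Comm. Pure Appl. Math. \textbf{73} (2020).

\bibitem{MourratWeber} J.-C. Mourrat and H.~Weber, \emph{The dynamic $\Phi^4_3$ model comes down from infinity}, Comm. Math. Phys. \textbf{356} (2017).

\bibitem{SS} J.~Sauer and R.~Steele, \emph{Pathwise global-in-time existence for the generalised KPZ equation in the full subcritical regime}, arXiv:2609.09096.

\bibitem{Sch} P.~Sch\"onbauer, \emph{Malliavin calculus and densities for singular stochastic partial differential equations}, Probab. Theory Related Fields \textbf{186} (2023).

\end{thebibliography}

\end{document}
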